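\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ve}{\varepsilon}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\bT}{\mathbf T}
\newcommand{\bE}{\mathbf E}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

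\title[Polylogarithmic complexity of mean convex flow]{Polylogarithmic complexity of mean convex mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the mean curvature flow of a closed mean convex hypersurface in $\R^{n+1}$ through all of its singularities, for any $n\ge2$ and with no assumption on their type. We show that the times at which the curvature reaches $1/\ve$ can be covered by $C|\log\ve|^C$ intervals of length $\ve$. We also show that the Betti numbers and the intrinsic diameter of a smooth time slice are bounded by a power of the logarithm of its maximal curvature. Thus the conjectures on the finiteness of singular times and on bounded diameter hold for mean convex flows in every dimension, up to powers of a logarithm. The constants depend only on $n$ and on a bound for the initial geometry. For such constants, logarithms are necessary in the bounds for the singular times and the Betti numbers. Both estimates follow from an approximation of the flow, down to scale $\ve$, by semialgebraic sets of complexity $C|\log\ve|^C$.
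\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A family of closed embedded hypersurfaces $M_t\subset\R^{n+1}$ is a mean curvature flow if it moves with velocity $-H\nu$. Such a flow becomes singular in finite time, and a basic question is how complicated the weak flow that continues it can be. In this paper $M_0=\partial\Omega$ is mean convex. The weak flow is then given by $M_t=\{u=t\}$, where the arrival time $u:\overline\Omega\to[0,\infty)$ is the viscosity solution (\cite{CGG}, \cite{ES}) of
\begin{equation}\label{eq-arrival}
\Delta u-\frac{D^2u(\nabla u,\nabla u)}{|\nabla u|^2}=-1,\qquad u|_{\partial\Omega}=0 .
\end{equation}
The singular points are the critical points of $u$, and the singular times are its critical values.

By the work of White (\cite{W1}, \cite{W2}, \cite{W3}), each singularity is modeled on a cylinder $\R^k\times\Sp^{n-k}$ with $0\le k\le n-1$. The simplest ones with $k\geq1$ are the nondegenerate neckpinches. Choi, Daskalopoulos and Sesum \cite{CDS}, and Sun and Xue \cite{SX}, showed that these persist under perturbation. Sz\'ekelyhidi (\cite{Sz1}, \cite{Sz2}) and Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} showed that a generic flow has only spherical and nondegenerate singularities, and hence finitely many. Genericity gives no bound on their number, and no information about a given initial hypersurface.

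For arbitrary initial data, Colding and Minicozzi \cite{CM3} proposed that $u$, which need not be $C^2$, should behave like a real analytic function. In particular, one expects finitely many singular times (see also \cite{W4}). A second conjecture asks that the intrinsic diameter stay bounded (see \cite{Du}, \cite{HJ}). Both are known when the axes of the singularities have dimension $k\le1$. Finiteness in that case is a recent theorem of Fang, Han and Wang \cite{FHW}. The diameter bound is due to Gianniotis and Haslhofer \cite{GH}, Du \cite{Du}, and, for all embedded surfaces in $\R^3$, Huang and Jiang \cite{HJ}.

Much less is known when $k\ge2$ is allowed, since singularities of different types may then accumulate at one another. The singular set is rectifiable \cite{CM1} and satisfies sharp volume estimates (\cite{CHN}, \cite{FL}), and its strata lie in $C^{2,\alpha}$ submanifolds after lower dimensional parts are removed \cite{SWX}. By \cite{CM1} the flow is smooth at almost every time if $n\le3$, but for large $n$ these results do not give this conclusion. For the Betti numbers and the diameter of $M_t$, the standard curvature integrals give bounds by powers of $\max H$.

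We now describe our setting. We say that $M_0$ is \emph{$\Gamma$-bounded} if its extrinsic diameter is at most $\Gamma$, if $H\ge1/\Gamma$, and if at each point it has interior and exterior tangent balls of radius $1/\Gamma$. Every smooth closed embedded hypersurface with $H>0$ is $\Gamma$-bounded for some $\Gamma$. We set $\max_{M_t}H=\infty$ at singular times. Our first result is the following.

\begin{theorem}\label{thm-times}
For every $n\ge2$ and $\Gamma$ there is a constant $C$ with the following property. If $M_0\subset\R^{n+1}$ is $\Gamma$-bounded and $0<\ve<\frac13$, then the set
\[
\big\{t\;:\;\max\nolimits_{M_t}H\ge1/\ve\big\},
\]
which contains all singular times, can be covered by at most $C|\log\ve|^C$ intervals of length $\ve$.
\end{theorem}

For a smooth closed hypersurface $M$, let $\mathrm b(M)$ be the sum of its rational Betti numbers, and let $\diam(M)$ be the sum of the intrinsic diameters of its components.

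\begin{theorem}\label{thm-top}
For every $n\ge2$ and $\Gamma$ there is a constant $C$ such that, if $M_0$ is $\Gamma$-bounded, then at every regular time
\[
\mathrm b(M_t)+\diam(M_t)\le C\,\big(\log(3+\max\nolimits_{M_t}H)\big)^C .
\]
\end{theorem}

\begin{corollary}\label{cor-int}
The set of singular times has Minkowski dimension zero. For every $p\in(0,1)$ and some $c=c(n,\Gamma)>0$, the integrals over the whole lifetime of the flow satisfy
\[
\int\big(\max\nolimits_{M_t}H\big)^p\,dt\le C(n,\Gamma,p),\qquad
\int\exp\Big(c\,\big(\mathrm b(M_t)+\diam(M_t)\big)^c\Big)\,dt\le C(n,\Gamma).
\]
\end{corollary}

Both theorems come from a quantitative form of the principle that $u$ resembles an analytic function. An analytic function is approximated within $\ve$ by polynomials of degree $C|\log\ve|$. We prove a similar statement for the graph of $u$, which is the spacetime track of the flow.

\begin{definition}
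A subset of $\R^N$ is \emph{semialgebraic of complexity at most $D$} if it is a Boolean combination of at most $D$ sets of the form $\{P\ge0\}$, where $P$ is a real polynomial of degree at most $D$.
\end{definition}

Fix $t_0=t_0(n,\Gamma)>0$ such that the flow is smooth, with $|A|\le C(n,\Gamma)$, for $t\le t_0$.

\begin{theorem}\label{thm-model}
For every $n\ge2$, $\Gamma$ and $\kappa\in(0,1)$ there is a constant $C$ with the following property. Let $M_0$ be $\Gamma$-bounded and $0<\ve<\frac13$. Then the graph of $u$ over $\{u\ge t_0\}$ is covered by at most $C|\log\ve|^C$ compact semialgebraic sets $S_i\subset\Omega\times\R$, each of complexity at most $C|\log\ve|^C$, and there are vectors $\va_i$ such that
\begin{equation}\label{eq-model}
|\nabla u(x)-\va_i|+|u(x)-t|^{1/2}\le\kappa\,(|\va_i|+\ve)\qquad\mbox{for all }(x,t)\in S_i .
\end{equation}
\end{theorem}

Since $|\nabla u|=1/H$, the sets $S_i$ follow each time slice to within a small fraction of its radius of curvature, wherever that radius is at least $\ve$.

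Theorem \ref{thm-times} has content even for surfaces, where each single flow has finitely many singular times, because its constant is uniform. Our last result shows that a uniform bound must contain a power of the logarithm.

\begin{theorem}\label{thm-sharp}
For every $n\ge2$ there are $\Gamma$, $c>0$ and a sequence $\ve\to0$ with the following property. For each $\ve$ in the sequence, some flow with $\Gamma$-bounded initial data has at least $c|\log\ve|^{1/2}$ singular times at mutual distance greater than $\ve$. The same flow has a time slice with $\max H\le1/\ve$ and at least $c|\log\ve|^{1/2}$ components.
\end{theorem}

\begin{remark}
We do not prove that a single flow with $n\ge3$ has finitely many singular times or bounded diameter. We also make no attempt to find the best exponents.
\end{remark}

\subsection{Outline of the proofs}
As in \cite{CDS}, we treat the center and the time of the rescaling as parameters, and ask for which parameters the unstable modes stay small. In \cite{CDS} one such parameter is found by a degree argument. We describe the set of all of them by polynomial inequalities. Put $\Lambda=|\log\ve|$. There are about $\Lambda$ dyadic scales between $1$ and $\ve$, and we can afford to lose a factor $\Lambda^C$ in total over all of them.

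In Section \ref{sec-max} we prove two localized maximum principles. They bound the influence of distant parts of the flow, however singular those parts may be.

In Section \ref{sec-cyl} we show that the scales around an almost singular point fall into boundedly many phases, in each of which the flow is close to one cylinder. The distances to the cylinders add up to at most $C\log\Lambda$, so the neutral modes of a perturbation grow by at most $\Lambda^C$. It follows that the almost singular points fall into $\Lambda^C$ classes, within each of which the flow looks nearly the same at every scale.

In Section \ref{sec-curv} we show that almost singular points which are close in space are unusually close in time. This gives a curvature bound on a region $\Lambda^2$ times larger than the parabolic scale. The region may contain caps, and need not be a graph over any cylinder.

In Section \ref{sec-model} we cut the equation off at the boundary of this region, with error $e^{-c\Lambda^2}$. The truncated equation is holomorphic, and it reduces to boundedly many equations in boundedly many unknowns. Their Taylor polynomials define the sets $S_i$. Theorems \ref{thm-times} and \ref{thm-top} are deduced in Section \ref{sec-appl}, and Theorem \ref{thm-sharp} is proved in Section \ref{sec-sharp}.

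Several ingredients go back to earlier work. Bounding near-critical values through polynomial approximation is Yomdin's method \cite{Y}. The count of scales at which the flow is not self-similar is from \cite{CHN}. The separation of modes follows Merle and Zaag \cite{MZ}, and the matrix equation for the neutral modes appears in \cite{DZ}, \cite{SX}, \cite{BL} and \cite{CDS}. Non-concentration estimates with a role similar to that of Section \ref{sec-max} are used in \cite{SWX} and \cite{Sz1}. Holomorphic dependence on the position along a one-dimensional axis is central in \cite{FHW}. The proof of Lemma \ref{lem-loc} adapts Caffarelli's convolution over balls \cite{Ca}, and Lemma \ref{lem-doubling} is a three-annulus argument in the manner of Simon \cite{Si}.

\subsection{Notation}
\begin{itemize}
\item Constants $C,c>0$ depend only on $n$ and $\Gamma$, unless we say otherwise. They may change from line to line.
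\item $\nabla$ and $D$ are Euclidean derivatives, $\nabla^M$ and $\Delta_M$ are intrinsic to $M_t$, and $\partial_t$ is the time derivative along the normal motion.
\item We write $u_{p,t}=u(p+\cdot)-t$ and $u_p=u_{p,u(p)}$.
\item For a linear subspace $Z\subset\R^{n+1}$ of dimension $k\le n-1$, the arrival time of the shrinking cylinder with axis $Z$ is $u_Z=-\dist(\cdot,Z)^2/(2(n-k))$.
\item With the radius $\sigma_0$ fixed in Lemma \ref{lem-weight}, we set
\[
\omega_r(x)=r^{-1}(r^2+|x|^2)^{3/2},\qquad \|h\|_r=\sup\nolimits_{B_{\sigma_0}}|h|/\omega_r .
\]
\end{itemize}

\section{Blow-up limits and localized maximum principles}\label{sec-max}

We first recall three properties of the flow. A $\Gamma$-bounded hypersurface is $\Gamma^{-2}$-noncollapsed and has bounded area, so their constants are uniform.

\smallskip
\noindent\textbf{(P1)} We have $|\nabla u|\le\Gamma$. On $\{u\ge t_0/4\}$ the function $u$ is $C^{1,1}$, with $|D^2u|\le C_0$. Away from its critical points it is smooth, $H=1/|\nabla u|$, and
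\begin{equation}\label{eq-gevrey}
|D^lu|\le(Cl)^{Cl}\,|\nabla u|^{2-l}\qquad(l\ge2).
\end{equation}
See \cite{CM2} and \cite[Theorem 1.8]{HK}. The dependence on $l$ arises as follows. By the latter theorem, the flow is a graph with bounded derivatives in a backward parabolic ball of radius $c|\nabla u|$. Such a graph is analytic in space with uniform bounds \cite{Fr}, and the equation turns these into Gevrey bounds in time. Gevrey bounds are preserved by the implicit function theorem \cite{Ko}.

\smallskip
\noindent\textbf{(P2)} Consider arrival times $u_i$ of $\Gamma$-bounded hypersurfaces, points with $u_i(p_i)\ge t_0/2$, and scales $s_i\to0$ with $|\nabla u_i(p_i)|/s_i\to0$. Then $s_i^{-2}(u_i)_{p_i}(s_i\,\cdot)$ subconverges in $C^1_{\rm loc}$ to an entire solution $U$, and smoothly where $\nabla U\ne0$. We call $U$ a \emph{blow-up limit}. By \cite[Theorem 1.14]{HK}, the sets $\{U\ge t\}$ are convex, and they move smoothly until they become extinct. Since $\nabla U(0)=0$, it follows that $U\le U(0)=0$, and that $\nabla U\neq0$ on $\{U<0\}$.

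\smallskip
\noindent\textbf{(P3)} The flow is a Brakke flow \cite{W1}, so Huisken's monotonicity formula \cite{H2} gives, for $u(p)\ge t_0/2$,
\[
\int_{-t_0/4}^0\int_{\{u_p=t,\ \nabla u_p\neq0\}}\Big|H-\frac{x\cdot\nu}{2|t|}\Big|^2\,|t|^{-n/2}e^{-|x|^2/4|t|}\,d\cH^n\,dt\le C .
\]

\smallskip
From now on a \emph{solution} is one of these arrival times, a blow-up limit, or a function $u_Z$, up to translation, parabolic scaling and addition of a constant. Along the regular part of a solution we set
\[
\cJ=\Delta_M+2\nabla^M\log H\cdot\nabla^M-\partial_t .
\]
Then $H\cJ h=(\Delta_M+|A|^2-\partial_t)(Hh)$. So $\cJ h=0$ exactly when the normal variation $Hh\nu$ solves the linearized flow, and $h$ is then the variation of the arrival time. We call such an $h$ a \emph{Jacobi field}. Constants and the partial derivatives of $u$ are Jacobi fields.

\begin{lemma}[Local comparison]\label{lem-loc}
Let $u_1,u_2$ be solutions in $B_{2\sigma}(p)$, let $h=u_1-u_2$, and set
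\[
D=\overline B_\sigma(p)\cap\{\min(u_1,u_2)\ge t\},\qquad D_0=D\cap\{\min(u_1,u_2)=t\}.
\]
Suppose that $p\in D$, and that $|\nabla u_i|\le\eta\sigma$ and $u_i\le t+\eta\sigma^2$ on $D$, where $\eta\le c$. Then
\begin{equation}\label{eq-loc}
h(p)\le\sup\nolimits_{D_0}h^++C\eta\sup\nolimits_Dh^+ .
\end{equation}
If $u_1=u_2$ and $u_1(p)>t$, then \eqref{eq-loc} holds for $h=a_0+\va\cdot\nabla u_1$, for all $a_0\in\R$ and $\va\in\R^{n+1}$.
\end{lemma}

\begin{proof}
Normalize so that $\sigma=1$, $p=0$ and $t=0$. Let $S=\sup_Dh^+\le\eta$, and assume $S>0$. Put $\varrho=KS$, for a large constant $K$ to be chosen, and
\[
\bar u(x)=\min\nolimits_{\overline B_\varrho(x)}u_2,\qquad F=u_1-(1+3nS)\,\bar u-S|x|^2 .
\]
On $D$ we have $|\bar u-u_2|\le\varrho(\eta+C_0\varrho)$, so $F=h-S|x|^2+O(\eta S)$. Hence \eqref{eq-loc} follows if the maximum of $F$ over $D$ is attained on $D_0$ or on $\{|x|=1\}$. Suppose that it is attained at some other point $x_0$, which is then an interior point of $D$.

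Let $z$ minimize $u_2$ over $\overline B_\varrho(x_0)$. Comparison with a shrinking sphere gives
\[
u_2(x)\ge u_2(z)+\frac{\varrho^2-|x-x_0|^2}{2n}
\]
in this ball. Therefore $z=x_0+\varrho e$ with $|e|=1$, and $\nabla u_2(z)=-\mu e$ with $\mu\ge\varrho/n$. Let $P$ be the projection onto $e^\perp$, let $\zeta=1/(n\mu)\le1/\varrho$, and define
\[
\psi(x)=u_2\Big(x+\varrho\,\frac{e+\zeta P(x-x_0)}{|e+\zeta P(x-x_0)|}\Big).
\]
Then $\psi\ge\bar u$, with equality at $x_0$. At $x_0$ we have $\nabla\psi=-\mu e$ and $|D^2\psi|\le4C_0+1$, and by \eqref{eq-arrival}
\[
\tr_{e^\perp}D^2\psi=-(1+\varrho\zeta)^2+n\mu\varrho\zeta^2\le-1-\frac{KS}{n\mu}.
\]
Let $\phi=(1+3nS)\psi+S|x|^2$, so that $u_1-\phi$ has a local maximum at $x_0$. If $K\ge4n$, then $\nabla\phi(x_0)\ne0$, and its direction is within $CS/\mu$ of $-e$. Equation \eqref{eq-arrival} for $u_1$ now gives
\[
-1\le\tr_{\nabla\phi^\perp}D^2\phi\le(1+3nS)\Big(-1-\frac{KS}{n\mu}+\frac{CS}{\mu}\Big)+2nS,
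\]
where $C$ does not depend on $K$. This is false if $K\ge nC$.

For the last assertion, apply \eqref{eq-loc} to $u_1(\cdot+s\va)+sa_0$ and $u_1$, divide by $s$, and let $s\downarrow0$.
\end{proof}

\begin{lemma}\label{lem-limit}
For every blow-up limit $U$, the set $Z_U=\{U=0\}$ is a linear subspace of dimension at most $n-1$, and $U$ is invariant under translations along it. Moreover $s^{-2}U(s\,\cdot)\to u_{Z_U}$ in $C^1_{\rm loc}$ as $s\to0$.
\end{lemma}

\begin{proof}
Suppose that $\{U\ge-1\}$ contains a ray with direction $e$. By convexity, $h=\partial_eU\ge0$ on $\{U\le-1\}$. Since $U\le0$ and $|D^2U|\le C_0$, we have $|\nabla U|\le C$ on $\{U\ge-1\}$. So Lemma \ref{lem-loc} applies with $t=-1$, any large $\sigma$, and $\eta=C/\sigma$. Applying it to $-h$ and letting $\sigma\to\infty$, we get $h\ge0$ everywhere.

Suppose $h>0$ on $\{U=-1\}$, and let $m>0$ be its minimum on the part of this set in $\overline B_\sigma$. The lemma applied to $m-h$ at the origin gives $m\le Cm/\sigma$, which is false for large $\sigma$. By the strong maximum principle, $h$ therefore vanishes on $\{U\le-1\}$. By the lemma it then vanishes everywhere.

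Thus $\{U\ge-1\}$ is the product of a subspace, along which $U$ is invariant, and a compact convex set. The compact factor has dimension at least two, because a slab does not move. It shrinks to a round point by \cite{H1} and \cite{GaH}.
\end{proof}

We say that $(p,t)$ is \emph{$r$-critical} if
\[
u(p)\ge t_0/2,\qquad|\nabla u(p)|\le c_0r,\qquad|u(p)-t|\le c_0r^2,
\]
where $c_0$ is fixed in the next lemma. We say that $p$ is $r$-critical if $(p,u(p))$ is.

\begin{lemma}[Weighted comparison]\label{lem-weight}
There are $\sigma_0,c_0>0$ with the following property. Let $r\le\sigma_0$, and let each of $u_1,u_2$ be either some $u_Z$, or $u_{p,t}$ for some $r$-critical $(p,t)$. Put $h=u_1-u_2$ and $m=\min(u_1,u_2)$. Then, with all suprema taken inside $B_{\sigma_0}$,
\[
\sup_{m\ge-r^2}\frac{|h|}{\omega_r}\le C\sup_{m=-r^2}\frac{|h|}{\omega_r}+Cr\sup|h| .
\]
\end{lemma}

\begin{proof}
Let $\eta$ be a small constant. Blow-up limits are nonpositive, so there is $\sigma_0\le t_0/(100\Gamma)$ such that $u_p(x)\le\eta^2|x|^2$ whenever $|\nabla u(p)|/\sigma_0\le|x|\le2\sigma_0$. For smaller $|x|$ we use the Hessian bound. If $c_0$ is small, we obtain $u_i\le r^2+\eta^2|x|^2$ in $B_{2\sigma_0}$.

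Set $\sigma(x)=\max(|x|/2,r/\eta)$, and consider a point $x$ with $m(x)\ge-r^2$. If $\sigma(x)>\sigma_0/4$, then $|h(x)|/\sigma(x)^3\le C\sup|h|$. Otherwise $u_i\le17\eta^2\sigma(x)^2$ in $B_{2\sigma(x)}(x)$. The Hessian bound then gives $|\nabla u_i|\le C\eta\sigma(x)$ on $B_{\sigma(x)}(x)\cap\{m\ge-r^2\}$. So Lemma \ref{lem-loc} applies to $\pm h$ in $B_{\sigma(x)}(x)$, and in this ball $\sigma\le\frac32\sigma(x)$. Hence
\[
\sup_{m\ge-r^2}\frac{|h|}{\sigma^3}\le4\sup_{m=-r^2}\frac{|h|}{\sigma^3}+C\eta\sup_{m\ge-r^2}\frac{|h|}{\sigma^3}+C(\sigma_0)\sup|h| .
\]
Fix $\eta$ so that $C\eta\le\frac12$. Since $\sigma^3$ is comparable to $r\omega_r$, the lemma follows.
\end{proof}

The drift in $\cJ$ is large where the curvature is large. The next lemma absorbs it by means of the function $|\nabla u|=1/H$.

\begin{lemma}[Barriers]\label{lem-barrier}
Let $W>0$ be a smooth function on $\R^{n+1}$ with $r|\nabla W|+r^2|D^2W|\le CW$. On the regular part of a solution, for $t_1\le t\le t_1+r^2$, there is a function $\psi$ with $W\le\psi\le CW$ and $\cJ\psi\le-\psi/r^2$.
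\end{lemma}

\begin{proof}
We have $|\nabla^M\log H|\le CH$, as well as
\[
\cJ W=\tr_{TM}D^2W+2\nabla^M\log H\cdot\nabla W,\qquad \cJ|\nabla u|=|A|^2/H\ge H/n .
\]
Let $f\ge1$ be smooth, nonincreasing, and constant on $[2,\infty)$. Then $\psi=W\,f(|\nabla u|/r)\,e^{K(t-t_1)/r^2}$ satisfies
\[
\frac{\cJ\psi}{\psi}\le\Big(C+\frac{f'}{nf}\Big)\frac Hr+\frac{C(f)-K}{r^2}.
\]
Choose $f$ with $f'\le-nCf$ on $[0,1]$. The first term is then nonpositive where $|\nabla u|\le r$, and at most $C/r^2$ elsewhere. Now take $K$ large.
\end{proof}

\section{The flow near a cylinder over many scales}\label{sec-cyl}

The goal of this section is Proposition \ref{prop-classes}, which sorts the almost singular points into few classes. We first pass from one scale $r$ to the next scale $\lambda r$.

Let $C_1\geq1$ bound the constants in Lemma \ref{lem-weight}, and in Lemma \ref{lem-barrier} for $W=\omega_r$. Fix $c_1\le\frac12$ such that $|u_p|\le r^2/2$ in $B_{c_1r}$ whenever $p$ is $r$-critical. We will take $\lambda\le\frac18$ so small that
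\begin{equation}\label{eq-outer}
C_1\,\omega_r(x)\le\frac{1}{2C_1}\,\omega_{\lambda r}(x)\qquad\mbox{for }|x|\ge c_1r .
\end{equation}

\subsection{One step}
Let $u_1$ be a solution with $\|u_1-u_Z\|_r\le\delta$, where $\delta$ is small depending on $\lambda$, and $r\le\delta\sigma_0$. Let $z\in Z$ be the axial variable, and put $y=z/\sqrt{-t}$, $\tau=-\log(-t)$ and $q=\sqrt{2(n-k)}$. By (P1) and interpolation, for $-2r^2\le t\le-\lambda^2r^2/8$ the set $\{u_1=t\}$ contains a graph over the cylinder, of radius $\sqrt{-t}\,(q+v(y,\theta,\tau))$, where $\theta\in\Sp^{n-k}$ and $|y|\le2\delta^{-1/10}$. This graph includes all points of $\{u_1=t\}$ in $B_r$. By interior estimates, each derivative of $v$ is at most $C_\lambda\delta(1+|y|)^3$. The rescaled flow equation (see \cite[Section 2]{CDS}) reads
\begin{equation}\label{eq-v}
v_\tau=\cL v-\frac{v^2}{2q}+O\big(|v||\nabla_\theta^2v|+|\nabla_\theta v|^2+|v|_{C^2}^3\big),\qquad
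\cL=\Delta_y-\frac y2\cdot\nabla_y+\frac{\Delta_\theta}{q^2}+1 .
\end{equation}
In the Gaussian $L^2$ space, the positive eigenspace $\cH_+$ of $\cL$ is spanned by $1,y_i,\theta_\alpha$, with eigenvalues $1$ and $\frac12$. Its dimension is $n+2$ for every $k$. The kernel $\cH_0$ is spanned by $y_iy_j-2\delta_{ij}$ and by the rotations $y_i\theta_\alpha$.

We consider two kinds of perturbations $h$, and associate a function $w$ with each.
\begin{enumerate}
\item[(a)] $h=u_1-u_2$, where also $\|u_2-u_Z\|_r\le\delta$, and $u_1,u_2$ satisfy the assumptions of Lemma \ref{lem-weight} at the scale $\lambda r$. Here $w=v_1-v_2$. We put $N=\|h\|_r$ and $N'=\|h\|_{\lambda r}$.
\item[(b)] $h$ is a Jacobi field with $|h|\le C_1N\omega_r$, defined for $-r^2\le t\le-\lambda^2r^2/4$ on a part of the flow of $u_1$ that contains the graph. Here $w$ is the corresponding variation of $v$. We let $N'$ be the supremum of $|h|/\omega_{\lambda r}$ at time $-\lambda^2r^2$.
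\end{enumerate}
In both cases $h=(1+o(1))\,2|t|w/q$ on the graph, as $\delta\to0$. Also $w_\tau=\cL w+\cE w$, where $\cE$ is a linear operator of second order whose coefficients and their derivatives are at most $C_\lambda\delta(1+|y|)^3$.

Fix a cutoff function $\chi$ that equals $1$ on $B_{2/3}$ and is supported in $B_1$. Let $V^+(s)$ and $V^0(s)$ be the projections of $\chi(\delta^{1/10}y)\,w$, at time $t=-s^2$, onto $\cH_+$ and $\cH_0$. Changing $\delta$ by a factor at most $2$ in the cutoff changes them by $O(\delta N)$.

\begin{lemma}\label{lem-step}
There are $\lambda$ and $\delta_*>0$ such that, for $\delta\le\delta_*$,
\begin{equation}\label{eq-step}
\begin{split}
|V^+(\lambda r)|&\ge2|V^+(r)|-C\delta N,\qquad |V^0(\lambda r)-V^0(r)|\le C\delta N,\\
N'&\le\tfrac12N+C\big(|V^+(r)|+|V^0(r)|+e\big).
\end{split}
\end{equation}
Here $e=r\sup_{B_{\sigma_0}}|h|$ in case {\rm(a)}, and $e=0$ in case {\rm(b)}.
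\end{lemma}

\begin{proof}
For the first line, multiply the equation for $w$ by the cutoff, the Gaussian weight and an eigenfunction, and move all spatial derivatives off $w$.

For the second line, normalize $r=N=1$ and put $\alpha=2/n$. We claim that on the part of the graph in $B_{c_1}$ with $t\le-\lambda^2/4$,
\begin{equation}\label{eq-inner}
|h|\le C\big(|V^+(1)|+|V^0(1)|\big)+C|x|^{2+\alpha}+o(1),
\end{equation}
where $C$ is independent of $\lambda$, and $o(1)\to0$ as $\delta\to0$ with $\lambda$ fixed. By interior estimates and compactness, it suffices to prove this for $\delta=0$. Then $|h|\le C(1+|z|)^3$, and
\[
h_t=\Delta_zh+\frac{\Delta_\theta h}{2(n-k)|t|}\qquad\mbox{for }t>-1 .
\]
Separating variables, we find for $|z|\le1$ and $t\ge-\frac12$ that
\[
h=f_0(z,t)+|t|^{1/2}\,\theta\cdot f_1(z,t)+O\big(|t|^{1+1/(n-k)}\big),
\]
where $f_0$ and $f_1$ solve the heat equation up to $t=0$ and have bounded derivatives. Expand them at the origin. The terms of $h$ of parabolic degree at most two are its components in $\cH_+\oplus\cH_0$, and the rest is $O(|x|^{2+\alpha})$. This proves \eqref{eq-inner}.

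On this part of the graph $|x|\ge\lambda/2$, so $|x|^{2+\alpha}\le C\lambda^\alpha\omega_\lambda$. Choose $\lambda$, and then $\delta_*$, so that the last two terms in \eqref{eq-inner} add up to at most $\omega_\lambda/(2C_1)$. For $|x|\ge c_1$ use \eqref{eq-outer}. In case (b) this finishes the proof. In case (a) we have bounded $|h|/\omega_\lambda$ on $\{\min(u_1,u_2)\le-\lambda^2\}$, and Lemma \ref{lem-weight} at the scale $\lambda$ covers the remaining points.
\end{proof}

We fix this $\lambda$, and set $r_j=\lambda^j\sigma_0$. The next lemma iterates \eqref{eq-step}, with the unstable modes estimated backwards from the last scale.

\begin{lemma}\label{lem-iter}
Let $0<\delta_j\le\delta_*$. Suppose that nonnegative numbers $N_j,P_j,Q_j$, where $a\le j\le b$, satisfy $Q_a\le CN_a$ and
\begin{gather*}
P_{j+1}\ge2P_j-C(\delta_jN_j+e),\qquad Q_{j+1}\le Q_j+C(\delta_jN_j+e),\\
N_{j+1}\le\tfrac12N_j+C(P_j+Q_j+e).
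\end{gather*}
There is $K$, depending only on $C$, such that if $\delta_*\le1/(10K)$, then
\[
\max_jN_j\le K\exp\Big(K\sum_j\delta_j\Big)\big(N_a+P_b+(b-a)e\big).
\]
\end{lemma}

\begin{proof}
Put $W_j=\exp(K\sum_{i<j}\delta_i)$, $X=\max N_j/W_j$ and $I=N_a+P_b+(b-a)e$. Then $\delta_iW_i\le(W_{i+1}-W_i)/K$ and $W_{i+1}\le1.2\,W_i$. Summing forwards for $Q$ and backwards for $P$, we get
\[
Q_j\le CI+\frac CKXW_j,\qquad P_j\le CI+C\sum_{i\ge j}2^{j-i}\delta_iXW_i\le CI+\frac CKXW_j .
\]
The third inequality then gives $N_j\le CI+(C/K)XW_j$. For large $K$ this implies $X\le2CI$.
\end{proof}

We fix $\delta_*$ so that both lemmas apply.

\subsection{Phases}

\begin{proposition}\label{prop-phases}
There is a constant $L\geq1$ with the following property. Let $p$ be $r_J$-critical, with $J\ge2$. Then all but $C$ of the indices $0,\dots,J$ lie in at most $C$ disjoint intervals, which we call \emph{phases}. For each phase $[a,b]$ there is an axis $Z$ such that, for $a\le j\le b$,
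\begin{equation}\label{eq-phase}
\|u_p-u_Z\|_{r_j}\le\frac{\delta_j}2\quad\mbox{and}\quad\lambda^j\le\delta_j,\qquad\mbox{where}\quad\delta_j=\frac{\delta_*L}{L+\min(j-a,b-j)} .
\end{equation}
In particular $\sum_j\delta_j\le C\log J$.
\end{proposition}

\begin{proof}
Let $d_j=\min_Z\|u_p-u_Z\|_{r_j}$.

\smallskip
\noindent\textbf{Step 1:} \emph{For each $\delta_0>0$, at most $C(\delta_0)$ indices have $d_j>\delta_0$.}

Otherwise there is a sequence of flows with more and more such indices. By (P3) we can choose among them indices $j$ with $j\to\infty$ and $J-j\to\infty$, such that the integral in (P3) over each time interval $[-r_{j-i}^2,-r_{j+i}^2]$, with $i$ fixed, tends to zero. The blow-up limit at the scales $r_j$ is self-similar, so it equals some $u_Z$ by Lemma \ref{lem-limit}. Since $|u_p|\le C(r_j^2+|x|^2)$, we get $d_j\to0$, a contradiction.

\smallskip
\noindent\textbf{Step 2:} \emph{Choice of axes.}

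Suppose that $d_j$ and $\lambda^j$ are at most $\delta$, where $\delta$ is small. Rotating the axis by a small angle $\phi=O(\delta)$ changes $v$ by a combination of the $y_i\theta_\alpha$ of size comparable to $\phi$, plus an error $O(\phi\delta)(1+|y|)^C$. Every such combination occurs in this way. Hence there is an axis $Z_j$ with $\|u_p-u_{Z_j}\|_{r_j}\le C\delta$, for which the rotational part of $V^0(r_j)$ is $O(\delta^2)$. Here $h=u_p-u_{Z_j}$ and $w=v$. By \eqref{eq-step}, the rotational part of $V^0(r_{j+1})$ with respect to $Z_j$ is also $O(\delta^2)$. So if $Z_{j+1}$ is chosen in the same way, then
\begin{equation}\label{eq-axes}
|Z_{j+1}-Z_j|\le C\delta^2 .
\end{equation}

\smallskip
\noindent\textbf{Step 3:} \emph{If $\delta_0$ is small and $d_j\le\delta_0$ on $[a,b]$, then $d_j\,(1+\min(j-a,b-j))\le C$ on $[a,b]$.}

Otherwise there is a sequence of such intervals with $\delta_0\to0$, along which the maximum of this product tends to infinity. Let the maximum be attained at $j_*$, and put $\delta=d_{j_*}$ and $D=\min(j_*-a,b-j_*)$. Then $\delta\to0$ and $D\delta\to\infty$. For $|j-j_*|\le D/2$ we have $d_j\le2\delta$ and $\lambda^j=o(\delta)$. Choose axes $Z_j$ as in Step 2, and identify consecutive ones by rotations of size $O(\delta^2)$. Write the nonrotational part of $V^0(r_j)$ as $y^TA_jy-2\tr A_j$, with $A_j$ symmetric.

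Around any index with $|j-j_*|\le D/4$, the functions $v/\delta$ subconverge to a solution of $v_\tau=\cL v$ that is bounded by $C(1+|y|)^3$ for all $\tau\in\R$. Such a solution is constant in $\tau$ and lies in $\cH_0$. Hence, uniformly for these $j$, we have $V^+(r_j)=o(\delta)$, and
\[
v=y^TA_jy-2\tr A_j+o(\delta)\qquad\mbox{in }C^2_{\rm loc}
\]
during the step from $r_j$ to $r_{j+1}$. The projection of $(y^TAy-2\tr A)^2$ onto $\cH_0$ is $8(y^TA^2y-2\tr A^2)$. The error term in \eqref{eq-v} contributes $o(\delta^2)$, and the change of axis contributes $O(\delta^3)$. Therefore
\begin{equation}\label{eq-riccati}
A_{j+1}=A_j-\ell A_j^2+o(\delta^2),\qquad\ell=8|\log\lambda|/q .
\end{equation}
Next we iterate the last inequality of \eqref{eq-step} over the $m$ steps before $j_*$, using \eqref{eq-axes}. This gives $\delta\le C2^{-m}\delta+C|A_{j_*}|+o(\delta)$. With $m$ large and fixed, we get $|A_{j_*}|\ge c\delta$.

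By \eqref{eq-riccati}, the functions $s\mapsto\delta^{-1}A_{j_*+\lfloor s/\delta\rfloor}$ subconverge to a nonzero symmetric solution of $B'=-\ell B^2$ on all of $\R$. There is no such solution, because each nonzero eigenvalue blows up in finite forward or backward time.

\smallskip
\noindent\textbf{Step 4:} \emph{Conclusion.}

Fix $\delta_0$ as in Step 3, and let $[a,b]$ be a maximal interval on which $d_j\le\delta_0$. Apply Step 2 with $\delta=C/(1+\min(j-a,b-j))$, at those indices where this number is small. Sum \eqref{eq-axes} from $j$ to the midpoint of $[a,b]$, and let $Z$ be the axis at the midpoint. We get $\|u_p-u_Z\|_{r_j}\le C/(1+\min(j-a,b-j))$. After $L$ indices are removed from each end of the interval, with $L$ large, we obtain \eqref{eq-phase}. Intervals that are too short are discarded.
\end{proof}

On a phase we always define $V^+(r_j)$ and $V^0(r_j)$ with the axis $Z$ and with $\delta=\delta_j$.

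\begin{proposition}\label{prop-classes}
Let $J\ge2$ and $0<\mu\le1/J$. The $r_J$-critical points can be divided into at most $C\mu^{-C}$ classes, such that any two points $p,p'$ of one class satisfy
\[
|p'-p|\le\mu,\qquad\|u_{p'}-u_p\|_{r_j}\le CJ^C\mu\quad\mbox{for }0\le j\le J .
\]
\end{proposition}

\begin{proof}
Move the axis of each phase to a nearest point of a fixed net of mesh $c/J$ in the Grassmannian. Then $\|u_p-u_Z\|_{r_j}\le\delta_j$ still holds. We put two points in the same class if
\begin{itemize}
\item they have the same phases and the same axes;
\item they lie in the same cube of a grid of cubes of diameter $\mu$;
\item at the last index $b$ of each phase, their vectors $V^+(r_b)$, computed for $u_p-u_Z$, lie in the same cube of such a grid.
\end{itemize}
This gives at most $C\mu^{-C}$ classes.

For $p,p'$ in one class let $h=u_{p'}-u_p$ and $N_j=\|h\|_{r_j}$. Then $\sup|h|\le C\mu$, so $N_0\le C\mu$. We always have $N_{j+1}\le\lambda^{-2}N_j$. On a phase $[a,b]$, the function $w$ is the difference of the two graph functions, so $|V^+(r_b)|\le\mu$ for $h$. Lemmas \ref{lem-step} and \ref{lem-iter} give $N_j\le CJ^C(N_a+\mu)$ on $[a,b]$. There are at most $C$ phases and at most $C$ other steps, and the estimate follows.
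\end{proof}

\section{A curvature estimate on large parabolic regions}\label{sec-curv}

The goal of this section is the following estimate. It makes no reference to the types of the singularities involved.

\begin{proposition}\label{prop-time}
There is $\beta>0$ with the following property, for all small $\gamma>0$. If $u(p)\ge t_0$, $\rho=|p'-p|\le\gamma$, and $|\nabla u(p)|,|\nabla u(p')|\le\gamma\rho$, then
\[
|u(p')-u(p)|\le C\gamma^\beta\rho^2 .
\]
\end{proposition}

The proof rests on the fact that $\dim\cH_+=n+2$ for every cylinder. For a blow-up limit $U$, let
\[
\cV_U=\big\{a_0+\va\cdot\nabla U+\vb\cdot x\;:\;a_0\in\R,\ \va\in Z_U^\perp,\ \vb\in Z_U\big\}.
\]
These are Jacobi fields. By Lemma \ref{lem-limit}, such a field equals $a_0+(\vb-\frac{\va}{n-k})\cdot x+o(|x|)$ near the origin, where $k=\dim Z_U$. So $\dim\cV_U=n+2$, and no nonzero element of $\cV_U$ is $o(|x|)$.

\begin{lemma}[Liouville theorem]\label{lem-liouville}
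Every Jacobi field on $\{U<0\}$ with $|h|=O((1+|x|)^{3/2})$ belongs to $\cV_U$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop-phases} to the sequence that defines $U$, down to the blow-up scale. After passing to a subsequence, consider the last phase whose length is unbounded. In the limit we obtain an axis $Z$ and a scale $s>0$ such that $\|U-u_Z\|_{s\lambda^{-i}}\le\delta_*$ for all $i\ge0$. The norms are now taken over $\R^{n+1}$.

Let $N(r)$ be the supremum of $|h|/\omega_r$ at time $-r^2$, so that $N(r)=O(r^{-1/2})$ as $r\to\infty$. Since $h$ grows more slowly than $\omega_r$, Lemma \ref{lem-barrier} and the maximum principle give $|h|\le C_1N(r)\omega_r$ at all later times. So we are in case (b) of Lemma \ref{lem-step}. Suppose that $V^+(s)=0$. Lemma \ref{lem-iter} on the scales from $s\lambda^{-m}$ to $s$ gives
\[
\max_{i\le m}N(s\lambda^{-i})\le Ce^{m/10}N(s\lambda^{-m})=O\big(e^{m/10}\lambda^{m/2}\big).
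\]
Letting $m\to\infty$, we get $h=0$. Thus $h\mapsto V^+(s)$ is injective on the space of fields in question. This space therefore has dimension at most $n+2$, and it contains $\cV_U$.
\end{proof}

\begin{lemma}\label{lem-compact}
Let $u^i\to U$ be the rescaled functions in {\rm(P2)}. Let $h_i=\va_i\cdot\nabla u^i$, and suppose that $\sup_{B_s}|h_i|\le Cs^{3/2}$ for $1\le s\le R_i$, where $R_i\to\infty$. Then a subsequence converges, locally uniformly on $\R^{n+1}$, to an element of $\cV_U$.
\end{lemma}

\begin{proof}
By interior estimates and Lemma \ref{lem-liouville}, a subsequence converges on $\{U<0\}$ to some $h\in\cV_U$. Let $x_i\to x\in Z_U$. Apply Lemma \ref{lem-loc} to $\pm(h_i-h(x))$ in $B_\sigma(x_i)$, with $t=-\sigma^4$. Since $|\nabla U|^2\le C|U|$, we may take $\eta=C\sigma$ for large $i$. This gives
\[
\limsup_i|h_i(x_i)-h(x)|\le\sup\nolimits_{B_{2\sigma}(x)}|h-h(x)|+O(\sigma).
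\]
Now let $\sigma\to0$.
\end{proof}

\begin{lemma}[Doubling]\label{lem-doubling}
Let $u(p)\ge t_0$, $\rho\le c$ and $|\nabla u(p)|\le c\rho$. For a unit vector $e$ put $f(s)=s^{-3/2}\sup_{B_s(p)}|\partial_eu|$. Then either $f(\rho)\le C$, or $f(s)\le Cf(\rho)$ for all $s\in[\rho,\sigma_0]$.
\end{lemma}

\begin{proof}
Call $s$ a \emph{record} if $f(s)=\max_{[s,\sigma_0]}f>0$. We claim that there is $c>0$ such that, if $s\le c$ is a record and $|\nabla u(p)|\le cs$, then $[cs,s/2]$ contains a record. If it does not, then $f\le3f(s)$ on $[cs,\sigma_0]$. Take a sequence of counterexamples with $c\to0$, and blow up at the scales $s$. Lemma \ref{lem-compact} gives $h\in\cV_U$ with $\sup_{B_1}|h|=1$ and $|h|\le3|x|^{3/2}$. This is impossible, and the claim follows.

If $[\rho,c]$ contains no record, then $f(\rho)\le\max_{[c,\sigma_0]}f\le C$. Otherwise repeated use of the claim gives a record $s\in[c\rho,\rho]$, and then $\max_{[\rho,\sigma_0]}f\le f(s)\le c^{-3/2}f(\rho)$.
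\end{proof}

\begin{lemma}[Splitting]\label{lem-split}
Let $u(p)\ge t_0$ and $\rho\le\gamma$, with $\gamma$ small. Suppose that $|\nabla u|\le\gamma\rho$ at the points $p,p+\rho e_1,\dots,p+\rho e_l$, where the $e_i$ are orthonormal. Then there is a subspace $E$ of dimension $l$ such that $|\partial_eu|\le\gamma^{1/3}\rho$ in $B_{4\rho}(p)$ for all unit vectors $e\in E$.
\end{lemma}

\begin{proof}
By John's theorem, the seminorm $[e]=\rho^{-1}\sup_{B_{4\rho}(p)}|\partial_eu|$ is within a factor $\sqrt{n+1}$ of the square root of a quadratic form. So if the conclusion fails, there is a subspace of dimension $n+2-l$ on which $[e]\ge c\gamma^{1/3}|e|$. Suppose that this happens along a sequence with $\gamma\to0$.

Since $\rho^{1/2}=o(\gamma^{1/3})$, the second alternative of Lemma \ref{lem-doubling} holds at the scale $4\rho$ for all unit vectors of this subspace. Choose a basis of the subspace that is orthonormal for the quadratic form, and blow up at the scales $\rho$. By Lemma \ref{lem-compact}, the corresponding derivatives converge to $n+2-l$ linearly independent elements of $\cV_U$. They vanish at $0,e_1,\dots,e_l$, because $\gamma=o(\gamma^{1/3})$.

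These points are critical for $U$, so they lie in $Z_U$. An element of $\cV_U$ vanishes at all of them only if $a_0=0$ and $\vb\cdot e_i=0$ for each $i$. Such elements form a space of dimension $n+1-l$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-time}]
Start with $p_0=p'$, $E_0=\{0\}$ and $\gamma_0=\gamma$. Suppose that we have found a point $p_l$ with $\rho_l=|p_l-p|\le\rho$, a subspace $E_l$ of dimension $l$, and a small $\gamma_l\geq\gamma$ such that
\[
|\nabla u(p)|,\ |\nabla u(p_l)|\le\gamma_l\rho_l,\qquad|\partial_eu|\le\gamma_l\rho_l\ \mbox{ in }B_{4\rho_l}(p)\mbox{ for unit }e\in E_l .
\]
If $\va\in E_l$ and $|\va|\le\rho_l$, then $|u(\cdot+\va)-u|\le\gamma_l\rho_l^2$ in $B_{3\rho_l}(p)$. By the Hessian bound,
\begin{equation}\label{eq-interp}
|\nabla u(\cdot+\va)-\nabla u|\le C\gamma_l^{1/2}\rho_l\qquad\mbox{in }B_{2\rho_l}(p).
\end{equation}
Let $p_{l+1}$ be the projection of $p_l$ onto $p+E_l^\perp$. Then $|u(p_{l+1})-u(p_l)|\le\gamma_l\rho^2$.

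If $\rho_{l+1}\le\gamma_l^{1/4}\rho_l$, then $|u(p_{l+1})-u(p)|\le C\gamma_l^{1/2}\rho^2$, and we stop. Otherwise let $e_1,\dots,e_l$ be an orthonormal basis of $E_l$. By \eqref{eq-interp} we have $|\nabla u|\le C\gamma_l^{1/4}\rho_{l+1}$ at $p$, at $p_{l+1}$, and at each $p+\rho_{l+1}e_i$. Lemma \ref{lem-split} then provides $E_{l+1}$, with $\gamma_{l+1}=C\gamma_l^{1/12}$. The process stops when $l=n+1$ at the latest, and adding the errors proves the proposition.
\end{proof}

\begin{corollary}\label{cor-curv}
There is a constant $B_1\geq3$ with the following property, for all large $\Lambda$. If $u(p)\ge t_0$, $r\le\Lambda^{-B_1}$ and $|\nabla u(p)|\le\Lambda^{-B_1}r$, then
\[
\Lambda^{-B_1}r\le|\nabla u_p|\le\Lambda^3r\qquad\mbox{on }\ \big\{|x|\le5\Lambda^2r,\ -2r^2\le u_p\le-\lambda^2r^2/8\big\}.
\]
\end{corollary}

\begin{proof}
The Hessian bound gives the upper estimate, and it also gives $|x|\ge cr$ on this set. If the lower estimate fails at $x$, then Proposition \ref{prop-time} applies to $p'=p+x$ with $\gamma=C\Lambda^{2-B_1}$. It gives $\lambda^2/8\le C\gamma^\beta\Lambda^4$, which is false if $B_1$ is large.
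\end{proof}

\section{The holomorphic model and the proof of Theorem \ref{thm-model}}\label{sec-model}

Throughout this section $\Lambda=|\log\ve|$ is large and $R=\Lambda^2$. Let $j_0$ be the smallest index with $r_{j_0}\le\Lambda^{-B_1}$. For a point $p$ with $u(p)\ge t_0$, let $J(p)$ be the largest integer with
\begin{equation}\label{eq-J}
r_{J(p)}\ge\Lambda^{B_1}\big(|\nabla u(p)|+\ve\big).
\end{equation}
Then $J(p)\le C\Lambda$. We fix a point $p$ with $J=J(p)>j_0$, and compare the flow around $p$ with its translates. For $\xi=(\xi',\xi'')\in\R^{n+1}\times\R$ we write
\[
u^\xi=u_{p+\xi',\,u(p)+\xi''},\qquad N_j(\xi)=\|u^\xi-u_p\|_{r_j}.
\]

\begin{proposition}\label{prop-chart}
Let $\mu=\Lambda^{-B}$, where $B\ge C$. There is a compact semialgebraic set $S\subset\R^{n+2}$, of complexity at most $\Lambda^C$, such that:
\begin{enumerate}
\item[(a)] if $|\xi|\le\mu^3$ and $N_j(\xi)\le\mu^3$ for $j_0\le j\le J$, then $\xi\in S$;
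\item[(b)] if $\xi\in S$, then $|\xi|\le\mu$ and $N_J(\xi)\le\mu^{1/2}$.
\end{enumerate}
\end{proposition}

The constants $C$ in the proof will not depend on $B$.

\subsection{The truncated equation}
For $j_0\le j\le J$ let
\[
M^j=\{u_p=-r_j^2\}\cap B_{2Rr_j},\qquad D_j=\{-r_j^2\le u_p\le-r_{j+1}^2/4\}\cap\overline B_{3Rr_j}.
\]
All norms on these sets are taken after parabolic scaling to $r_j=1$, and functions scale like time. By Corollary \ref{cor-curv} and (P1), the scaled flow near $D_j$ satisfies $\Lambda^{-C}\le H\le\Lambda^C$, and it has bounded geometry at the scale $\Lambda^{-C}$. H\"older norms are computed in charts of this size, so local Schauder estimates hold with constants $\Lambda^C$. Let $E_j=C^{2,1/2}(M^j)$.

The normal graph $\{x+Hh\,\nu\}$ over the flow of $u_p$ moves by mean curvature if and only if
\begin{equation}\label{eq-graph}
\cJ h+\cQ(h)=0 .
\end{equation}
Here $\cQ$ is a rational function of $h$ and its spatial derivatives of order at most two, and it vanishes to second order at $h=0$. It is therefore a holomorphic map from the complex ball of radius $\Lambda^{-C}$ in the parabolic space $C^{2,1/2}$ to $C^{0,1/2}$, and $\|\cQ(h)\|\le\Lambda^C\|h\|^2$.

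Let $\chi_j(x)=\chi(2x/(3Rr_j))$, which equals $1$ on $B_{Rr_j}$. Given $g\in E_j$, we consider the problem
\begin{equation}\label{eq-trunc}
\cJ h+\chi_j\cQ(h)=0\ \mbox{ in }D_j,\qquad h=\chi_jg\ \mbox{ at }t=-r_j^2,\qquad h=0\ \mbox{ on }|x|=3Rr_j .
\end{equation}
The lateral boundary may be irregular. We understand the boundary condition in the generalized sense, so that the linear problem is solved by the Feynman--Kac formula for the diffusion killed at this boundary. That solution depends linearly on the data, and it obeys the comparison principle with positive supersolutions.

\begin{lemma}\label{lem-Phi}
There is $\varrho_0=\Lambda^{-C}$ with the following property. For $j_0\le j<J$ and complex $g$ with $\|g\|<\varrho_0$, problem \eqref{eq-trunc} has a unique small solution. Its restriction $\Phi_j(g)\in E_{j+1}$ is holomorphic in $g$, is real for real $g$, and satisfies $\|\Phi_j(g)\|\le\Lambda^C\|g\|$.

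Moreover, let $h$ be any real solution of \eqref{eq-graph} on $D_j\cap B_{2Rr_j}$, with norm less than $\varrho_0$ and initial value $g$. Then
\begin{equation}\label{eq-tail}
\big\|h|_{M^{j+1}}-\Phi_j(g)\big\|\le e^{-\Lambda^2/4},\qquad
\sup_{D_j\cap B_{r_j}}r_j^{-2}|h|\le\Lambda^C\|g\|+e^{-\Lambda^2/4}.
\end{equation}
\end{lemma}

\begin{proof}
Take $r_j=1$. The solution of the linear problem with initial value $\chi_jg$ and source $\chi_jf$ is bounded by $\sup|g|+\sup|f|$. By local Schauder estimates, its $C^{2,1/2}$ norm on $D_j\cap B_{2R}$ is at most $\Lambda^C(\|g\|+\|f\|)$. Only this part of the solution enters $\chi_j\cQ$. The contraction principle gives the first assertion.

Let $d$ be the difference between $h$ and the solution of \eqref{eq-trunc}. In $D_j\cap B_R$ it vanishes initially and satisfies $|d|\le1$. It solves $\cJ d+\cE d=0$ there, where $\cE$ is a linear spatial operator of second order whose coefficients have H\"older norm at most $\Lambda^C\varrho_0$. Let $\psi$ be the barrier constructed in Lemma \ref{lem-barrier} from $W=\exp\sqrt{1+|x|^2}$. Its first two derivatives are at most $\Lambda^C\psi$. So $(\cJ+\cE)\psi<0$ if $\varrho_0$ is a high enough power of $1/\Lambda$. The maximum principle for $d/\psi$ gives $|d|\le Ce^{|x|-R}$. Since $M^{j+1}\subset B_{R/4}$, Schauder estimates give \eqref{eq-tail}.
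\end{proof}

Let $L_j=D\Phi_j(0)$, which is the solution operator of \eqref{eq-trunc} with $\cQ=0$. Let $\bE=E_{j_0}\oplus\dots\oplus E_J$ with the maximum norm, and define $\bT:\bE\to\bE$ by
\[
(\bT g)_{j_0}=g_{j_0},\qquad(\bT g)_{j+1}=g_{j+1}-L_jg_j .
\]
The operator $\bT$ is invertible, and $\|\bT\|\le\Lambda^C$. Its inverse can be as large as a power of $1/\ve$, but only in boundedly many directions.

\begin{lemma}\label{lem-linear}
There is a projection $P$ of $\bE$, with $\|P\|\le C$ and $\dim\ker P\le C$, such that $\|\bT^{-1}P\|\le\Lambda^C$.
\end{lemma}

\begin{proof}
Intersect the phases of $p$ with $[j_0,J]$. Let $\bE_0$ be the subspace of those $g$ for which $V^+(r_b)$, computed from $g_b$, vanishes at the last index $b$ of each phase. It is closed and has codimension at most $C$.

Let $g\in\bE_0$, and put $e=\|\bT g\|$ and $N_j=\sup_{M^j}|g_j|/\omega_{r_j}$. By Lemma \ref{lem-barrier}, the linear solution with initial value $\chi_jg_j$ is bounded by $C_1N_j\omega_{r_j}$. So $N_{j+1}\le C(N_j+e)$ for every $j$, and on a phase we are in case (b) of Lemma \ref{lem-step}. Lemma \ref{lem-iter} gives $N_j\le\Lambda^C(N_a+e)$ on a phase $[a,b]$. Since $N_{j_0}\le e$, we get $N_j\le\Lambda^Ce$ for all $j$. Interior estimates give $\|L_jg_j\|\le\Lambda^CN_j$. Hence $\|g\|\le\Lambda^C\|\bT g\|$ on $\bE_0$.

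Take for $P$ a projection onto $\bT\bE_0$. One of norm at most $C$ is obtained by lifting an Auerbach basis of the quotient space.
\end{proof}

We next describe the translates in these terms. Suppose that $N_j(\xi)\le\Lambda^{-C}$. By the Hessian bound, $\nabla u^\xi$ is close to $\nabla u_p$ near $D_j$. By \eqref{eq-gevrey} and interpolation, the flow of $u^\xi$ is then a normal graph over $D_j$, of a solution $h$ of \eqref{eq-graph} with
\begin{equation}\label{eq-graphnorm}
\|h\|\le\Lambda^CN_j(\xi)^{1/2}.
\end{equation}
We denote its restriction to $M^j$ by $g_j(\xi)$.

Since $r_{j_0}\ge\Lambda^{-C}$, we have $N_{j_0}(\xi)\le\Lambda^C|\xi|$. So $g_{j_0}(\xi)$ is defined for $|\xi|\le\Lambda^{-C}$, by the implicit equation
\[
u^\xi\big(x+Hg_{j_0}\nu\big)=-r_{j_0}^2 .
\]
By \eqref{eq-gevrey} and the Gevrey implicit function theorem, its derivatives of order $l$ in $\xi$ have norm at most $(\Lambda l)^{Cl}$ in $E_{j_0}$. Let $G(\xi)$ be its Taylor polynomial at $0$ of degree $\lceil\Lambda^2\rceil$. After the ball $|\xi|\le\Lambda^{-C}$ is shrunk by another power of $\Lambda$, we have in it
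\begin{equation}\label{eq-G}
\|G(\xi)\|\le\Lambda^C|\xi|\ \ \mbox{for complex }\xi,\qquad\|G(\xi)-g_{j_0}(\xi)\|\le e^{-\Lambda^2}\ \ \mbox{for real }\xi .
\end{equation}

\subsection{The proof of Proposition \ref{prop-chart}}

\noindent\textbf{Step 1:} \emph{Construction of $S$.}

Define $F(g,\xi)\in\bE$ by
\[
F_{j_0}=G(\xi),\qquad F_{j+1}=\Phi_j(g_j)-L_jg_j .
\]
Then $\bT g=F(g,\xi)$ says that $g$ is the orbit of $G(\xi)$ under the maps $\Phi_j$. By Cauchy's estimates, $\|D_gF\|\le\Lambda^C\|g\|$ for $\|g\|\le\varrho_0/2$.

Let $\zeta$ range over the space $\bT^{-1}\ker P$, whose dimension is at most $C$. For complex $(\xi,\zeta)$ in a ball of radius $\Lambda^{-C}$, Lemma \ref{lem-linear} and the contraction principle give a unique small solution of
\begin{equation}\label{eq-fixed}
\hat g=\bT^{-1}PF(\hat g,\xi)+\zeta .
\end{equation}
It is holomorphic in $(\xi,\zeta)$, and $\|\hat g\|\le\Lambda^C(|\xi|+\|\zeta\|)$. The defect
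\[
\Psi(\xi,\zeta)=\bT\hat g-F(\hat g,\xi)=\bT\zeta-(1-P)F(\hat g,\xi)
\]
is holomorphic, takes values in $\ker P$, and is bounded by $1$.

Choose Euclidean norms on $\bT^{-1}\ker P$ and on $\ker P$ that are within a factor $C$ of the given norms. Let $\hat\Psi$ be the Taylor polynomial of $\Psi$ of degree $\lceil\Lambda^2\rceil$. If $B$ is large, then $|\hat\Psi-\Psi|\le e^{-\Lambda^2}$ for $|\xi|,|\zeta|\le\mu$. We let $S$ be the projection to the $\xi$ variables of the real set
\[
\big\{(\xi,\zeta)\;:\;|\xi|\le\mu,\ |\zeta|\le\mu,\ |\hat\Psi(\xi,\zeta)|\le e^{-\Lambda^{3/2}}\big\}.
\]
This set is defined by three inequalities of degree at most $C\Lambda^2$, in at most $C$ variables. By quantifier elimination \cite[Chapter 14]{BPR}, $S$ has complexity at most $\Lambda^C$.

\smallskip
\noindent\textbf{Step 2:} \emph{Proof of {\rm(a)}.}

By \eqref{eq-graphnorm}, the sequence $g=(g_j(\xi))$ satisfies $\|g\|\le\Lambda^C\mu^{3/2}$. By \eqref{eq-tail} and \eqref{eq-G}, we have $\|\bT g-F(g,\xi)\|\le e^{-\Lambda^2/4}$. Put $\zeta=g-\bT^{-1}P\bT g$. Then $\bT\zeta\in\ker P$ and $|\zeta|\le\Lambda^C\mu^{3/2}\le\mu$. Also $g$ satisfies \eqref{eq-fixed} up to an error $\Lambda^Ce^{-\Lambda^2/4}$. Since the right-hand side of \eqref{eq-fixed} is a contraction, $\|g-\hat g(\xi,\zeta)\|\le\Lambda^Ce^{-\Lambda^2/4}$. Hence $|\Psi(\xi,\zeta)|\le\Lambda^Ce^{-\Lambda^2/4}$, and $\xi\in S$.

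\smallskip
\noindent\textbf{Step 3:} \emph{Proof of {\rm(b)}.}

Let $\xi\in S$, choose a corresponding $\zeta$, and let $\hat g=\hat g(\xi,\zeta)$. Then $\|\hat g\|\le\Lambda^C\mu$, and $\hat g$ is an orbit of $G(\xi)$ up to errors $Ce^{-\Lambda^{3/2}}$ at each step. We show by induction on $j$ that
\begin{equation}\label{eq-induction}
N_j(\xi)\le\mu^{1/2},\qquad\|g_j(\xi)-\hat g_j\|\le\Lambda^{C(j-j_0+1)}e^{-\Lambda^{3/2}} .
\end{equation}
Since $J\le C\Lambda$, the last quantity is always less than $\mu$. For $j=j_0$ both estimates hold, by $N_{j_0}(\xi)\le\Lambda^C\mu$ and \eqref{eq-G}.

Assume \eqref{eq-induction} for some $j<J$. By \eqref{eq-graphnorm} we may apply \eqref{eq-tail}. Its first estimate gives the second part of \eqref{eq-induction} for $j+1$, because $\Phi_j$ has Lipschitz constant $\Lambda^C$. Its second estimate gives
\begin{equation}\label{eq-core}
|u^\xi-u_p|\le\Lambda^C\mu\,r_j^2\qquad\mbox{on }D_j\cap B_{r_j}.
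\end{equation}
From $N_j(\xi)\le\mu^{1/2}$ and the Hessian bound we get
\begin{equation}\label{eq-center}
|u^\xi(0)|\le\mu^{1/2}r_j^2,\qquad|\nabla u^\xi(0)-\nabla u(p)|\le C\mu^{1/4}r_j .
\end{equation}
So $(p,u(p))+\xi$ is $r_{j+1}$-critical, and Lemma \ref{lem-weight} applies at the scale $r_{j+1}$. A point with $\min(u^\xi,u_p)\le-r_{j+1}^2$ either has $|x|\ge c_1r_j$, or lies in $D_j\cap B_{r_j}$. We use \eqref{eq-outer} in the first case and \eqref{eq-core} in the second. This gives
\[
N_{j+1}(\xi)\le\tfrac12N_j(\xi)+\Lambda^C\mu\le\mu^{1/2},
\]
which completes the induction and the proof of Proposition \ref{prop-chart}. \qed

\subsection{The proof of Theorem \ref{thm-model}}
It is enough to treat small $\ve$. Constants may now depend on $\kappa$.

A point with $J(p)\le j_0$ has $|\nabla u(p)|+\ve\ge\Lambda^{-C}$. We cover the graph over these points by spacetime cubes whose side is a large power of $1/\Lambda$. For $\va_i$ we take the gradient at one such point of the cube. Then \eqref{eq-model} follows from (P1).

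For each $J$ with $j_0<J\le C\Lambda$, divide the points with $J(p)=J$ into classes by Proposition \ref{prop-classes}, with $\mu^4$ in place of $\mu$. There are at most $\Lambda^{CB}$ classes in all. Choose a point $p$ in each class, let $S$ be given by Proposition \ref{prop-chart}, and set
\[
S_i=(p,u(p))+S,\qquad\va_i=\nabla u(p).
\]
If $p'$ is in the class of $p$ and $\xi=(p'-p,u(p')-u(p))$, then $u^\xi=u_{p'}$. For large $B$ we have $|\xi|\le\mu^3$ and $N_j(\xi)\le\Lambda^C\mu^4\le\mu^3$. So $(p',u(p'))\in S_i$ by part (a).

By part (b), the estimates \eqref{eq-center} hold with $j=J$ for every $\xi\in S$. By \eqref{eq-J} we have $r_J\le\lambda^{-1}\Lambda^{B_1}(|\va_i|+\ve)$. This gives \eqref{eq-model} once $B$ is fixed large enough. \qed

\section{Singular times, topology and diameter}\label{sec-appl}

We use the following facts about a compact semialgebraic set of complexity $D$, contained in a ball of bounded radius in a space of fixed dimension. Its projections have complexity at most $CD^C$. The sum of its Betti numbers is at most $CD^C$. Two points in the same component can be joined inside the set by a path of length at most $CD^C$. See \cite[Chapters 14, 7 and 16]{BPR} and \cite{GV}. The last fact follows from Crofton's formula, applied to the curves of a roadmap.

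We apply Theorem \ref{thm-model} with a small constant $\kappa$. Times $t\le t_0$ cause no difficulty, because there $M_t$ has bounded curvature and bounded area.

\begin{proof}[Proof of Theorem \ref{thm-times}]
Suppose that $|\nabla u(x)|\le\ve$ and $(x,u(x))\in S_i$. By \eqref{eq-model} we have $|\va_i|\le3\ve$, so $|\nabla u|\le5\ve$ on the projection of $S_i$ to $\Omega$. This projection has at most $C\Lambda^C$ components. Integrating $\nabla u$ along paths, we see that $u$ oscillates by at most $C\Lambda^C\ve$ on each of them. Summing over $i$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-top}]
Let $1/\ve=3+\max_{M_t}H$, so that $|\nabla u|\ge\ve$ on $M_t$. Let $X$ be the union of those time $t$ slices of the sets $S_i$ which meet $M_t$. Then $X$ contains $M_t$, and it is a compact semialgebraic set of complexity at most $C\Lambda^C$. For these sets, \eqref{eq-model} gives $|\va_i|\ge\ve/2$, and therefore
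\[
\nabla u\ne0\quad\mbox{and}\quad|u-t|\le36\kappa^2|\nabla u|^2\qquad\mbox{on }X .
\]

From $x\in X$, follow the vector field $\nabla u/|\nabla u|^2$ for the time $t-u(x)$. Along the way $|\nabla u|^2$ changes at a rate at most $2C_0$. For small $\kappa$ it stays within a factor $2$ of its initial value, so the path exists and ends on $M_t$. The derivative of the vector field is at most $C/|\nabla u|^2$, so the resulting map has differential bounded by $C$.

We have constructed a retraction of $X$ onto $M_t$ that increases lengths by at most a factor $C$. Hence $\mathrm b(M_t)\le\mathrm b(X)\le C\Lambda^C$, and each component of $M_t$ has intrinsic diameter at most $C\Lambda^C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-int}]
The dimension bound is immediate from Theorem \ref{thm-times}. That theorem also shows that the times with $\max H\ge1/\ve$ have measure at most $C\ve|\log\ve|^C$. Since the lifetime of the flow is bounded, this gives the first integral estimate. By Theorem \ref{thm-top}, the second integrand is at most $(3+\max H)^{1/2}$ if $c$ is small.
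\end{proof}

\section{The necessity of the logarithm}\label{sec-sharp}

We prove Theorem \ref{thm-sharp} by perturbing a collapsing ring.

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
Write $x=(x',x_{n+1})$, and let $u^0$ be the arrival time of the mean convex domain
\[
\big\{(|x'|-1)^2+x_{n+1}^2<(2n)^{-2}\big\}.
\]
It is $O(n)$-invariant. At a critical point, the axis of the tangent cylinder is therefore the tangent space of the orbit. So on a cross-sectional disk, each critical point is an isolated local maximum. By the Poincar\'e--Hopf theorem there is exactly one. Thus the flow is smooth until it collapses onto an $(n-1)$-sphere at a time $T$, and $|\nabla u^0|^2$ is comparable to $T-u^0$.

\smallskip
\noindent\textbf{Step 1:} \emph{The linear problem.}

Let $Y$ be a spherical harmonic of degree $l$ in $x'/|x'|$. The Jacobi field with initial value $Y$ is $m_lY$, where $m_l$ is invariant and solves
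\[
\cJ m_l=l(l+n-2)|x'|^{-2}m_l,\qquad m_l|_{t=0}=1 .
\]
By the maximum principle $e^{-Cl^2}\le m_l\le1$. On each time interval $[T-s,T-s/4]$, the rescaled flow has bounded geometry and its profile curve has bounded length. The Harnack inequality on these intervals shows that the oscillation of $m_l$ on $\{T-s\le u^0<T\}$ is at most $Cl^2s^c$. In particular, $m_l$ has a limit $\bar m_l\ge e^{-Cl^2}$ as $t\to T$.

Let $\phi$ be the polar angle on $\Sp^{n-1}$, and let $F=\cos N\phi+\cos\phi$, with $N$ large. Then $F=\sum_{l\le N}Y_l$ is a sum of spherical harmonics. Put $f=\sum_lY_l/\bar m_l$, and let $h$ be the Jacobi field with initial value $f$. Then $\|f\|_{C^4}\le e^{CN^2}$, and $|h-F|\le e^{CN^2}s^c$ for $T-2s\le t<T$.

\smallskip
\noindent\textbf{Step 2:} \emph{The perturbed flow.}

Let $u^a$ be the arrival time of the normal graph of $aHf$ over the initial ring. By the comparison principle, $|u^a-u^0|\le e^{CN^2}a$. On each of the time intervals above, a small perturbation grows by at most a fixed factor, and it differs from its linearization by a quadratic error. Hence, if $a\le e^{-CN^2}s^C$,
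\[
|u^a-u^0-ah|\le e^{CN^2}a^2s^{-C}\qquad\mbox{on }\{T-2s\le u^0\le T-s/2\}.
\]
Let $u^0(p)\ge T-s/2$. We apply Lemma \ref{lem-loc} to $u^a-aF(p)$ and $u^0$, in both orders, with $t=T-s$, $\sigma=s^{1/4}$ and $\eta=Cs^{1/4}$. This gives
\[
|u^a-u^0-aF|\le e^{CN^2}\big(as^c+a^2s^{-C}\big)\qquad\mbox{on }\{u^0\ge T-s/2\}.
\]
Take $s=e^{-C_2N^2}$ and $a=e^{-C_3N^2}$, with $C_2$ large and $C_3$ much larger. The right-hand side is then at most $a/N^2$. The initial data converge to the ring as $N\to\infty$, so they are $\Gamma$-bounded for a fixed $\Gamma$.

\smallskip
\noindent\textbf{Step 3:} \emph{Counting.}

There are at least $N/7$ angles $\phi_i=2\pi i/N$ in $[\pi/3,2\pi/3]$. On the boundary of the region
\[
\{|\phi-\phi_i|\le\pi/N,\ u^0\ge T-s/2\}
\]
we have $u^a\le T-a/3$. The maximum of $u^a$ over this region is
\[
T+a\big(1+\cos\phi_i+O(N^{-2})\big)\ge T+a/3 .
\]
These maxima are singular times, and their mutual distances are at least $a/N$. Moreover, $\{u^a\ge t\}$ has at least $N/7$ components whenever $|t-T|\le a/4$.

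Put $\ve=a^2$, so that $N=c|\log\ve|^{1/2}$. By Theorem \ref{thm-times}, some $t$ with $|t-T|\le a/4$ has $\max H\le1/\ve$. This completes the proof.
\end{proof}

\end{document}
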